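\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[left=28mm,right=28mm,top=25mm,bottom=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{ques}{Question}[section]
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{definot}[thm]{Definition and Notation}
\newtheorem{defirem}[thm]{Definition and Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\findim}{findim}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Spec}{Spec}
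\DeclareMathOperator{\Coker}{Coker}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title{Test modules, specialization and Auslander's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16E30, 16E10, 16G10}

\begin{abstract}
Over every field, we construct a finite dimensional algebra that satisfies Auslander's condition on vanishing of cohomology on both sides, but does not satisfy the uniform Auslander condition. This gives a negative answer to a question of Christensen and Holm. On the way, we show that Auslander's condition is not left-right symmetric and does not force the finitistic dimension to be finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

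Auslander's condition is a boundedness property for the cohomology of finitely generated modules over a left Noetherian ring $A$. It reads as follows.
\begin{enumerate}
\item[(AC)] For each $M$ there is an integer $b_M$ such that, for each $N$, if $\Ext^i_A(M,N)=0$ for $i\gg0$ then $\Ext_A^i(M,N)=0$ for $i>b_M$.
\end{enumerate}
When one integer serves for all $M$, the ring satisfies the \emph{uniform Auslander condition} (UAC). Auslander conjectured that all Artin algebras satisfy (AC), and Jorgensen and \c{S}ega found a counterexample in \cite{JS}. Christensen and Holm \cite{CH} then studied the rings that do satisfy (AC), and proved the Auslander--Reiten conjecture for them. Regular rings of infinite Krull dimension satisfy (AC) and not (UAC), but their work left the following question open.

\begin{ques}[\cite{CH}]\label{QUniform}
Does every Artin algebra that satisfies {\rm(AC)} satisfy {\rm(UAC)}?
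\end{ques}

We show that the answer is no over every field, even if (AC) is assumed for both the algebra and its opposite (see Corollary \ref{Main}). Our route passes through a second question arising from the same work. It is motivated by Auslander's observation that a finite dimensional algebra has finite finitistic dimension when its enveloping algebra satisfies (AC).

\begin{ques}[see \cite{CH}]\label{QFindim}
Let $A$ be an Artin algebra that satisfies {\rm(AC)}. Is the finitistic dimension of $A$ finite? Does $A^{\rm op}$ satisfy {\rm(AC)}?
\end{ques}

Both parts have a negative answer, again over every field (see Corollary \ref{OneSided}). The same example shows that (AC) can be lost by tensoring with an algebra of global dimension at most two.

There has been recent progress on neighbouring problems. Lyle and Nasseh \cite{LN} gave a counterexample to the localization problem for AB rings, and Wu and Wei \cite{WW} compared Auslander bounds along recollements and arrow removal. The Auslander--Reiten, Nakayama and finitistic dimension conjectures are now known to fail for Artin algebras \cite{O1,O2,O3}. Those failures do not by themselves decide the questions above. Indeed, an algebra violating the Auslander--Reiten conjecture cannot satisfy (AC), and to establish (AC) one must control all pairs of modules. As far as we know, no Artin algebra separating (AC) from (UAC) was available.

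Our answer to Question \ref{QUniform} has a point in common with Tavanfar's ascent theorem for test modules \cite[Section 3.2]{T}. He spreads a vanishing of Tor out over transcendental parameters and then specializes them. A priori each homological degree excludes its own set of specializations. His key point is that, for a test module of finite complete intersection dimension, one polynomial accounts for all high degrees. We build an algebra in which a similar uniformity is forced. It is assembled from a family of algebras over the projective line. If $\Tor_i(N,M)=0$ for $i\gg0$, then a test module argument confines all the high Tor to a single finite set of values of the parameter, depending only on $N$. The fibers at these values supply the bound required by (AC). The bound for the fiber at a root of unity grows with the order of that root, and so (UAC) fails.

Section 2 constructs a finitely presented algebra with an exact functor that kills each finite dimensional module after finitely many, but arbitrarily many, steps. In Section 3 we turn it into finite dimensional algebras over which every module of infinite projective dimension is a test module, and we answer Question \ref{QFindim}. Section 4 contains the specialization argument and the answer to Question \ref{QUniform}. The constructions we borrow are listed in Remark \ref{Credits}. Our algebras are not commutative, and we do not settle Question \ref{QUniform} for commutative local rings.

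\section{Corner systems}

In this section we study an algebra together with a homomorphism into one of its corners. After fixing notation we give the example that is used throughout, and then we represent the associated functor by a complex of bimodules.

\subsection{Preliminaries}

Throughout, $k$ is an arbitrary field. Modules are left modules unless stated otherwise, and modules over a finite dimensional algebra are finite dimensional. The finitistic dimension $\findim A$ is the supremum of the finite projective dimensions of such modules, and $\Omega$ denotes the syzygy in a minimal projective resolution. Complexes are indexed homologically, with $Y[1]_n=Y_{n-1}$.

\begin{conv}
The letter $C$ denotes either $k$ or a ring obtained from $k[q,q^{-1}]$ by inverting one non-zero element. Bimodules over $C$-algebras are $C$-central, and in Sections 2 and 3 an unadorned tensor product is over $C$. A \emph{residue field} of $C$ is a quotient $\kappa$ by a maximal ideal, so it is finite over $k$. A subscript $\kappa$ denotes base change to $\kappa$.
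\end{conv}

\begin{defirem}\label{Corner}
A \emph{corner system} over $C$ is a triple $(B,e,\alpha)$, where $B$ is a finitely presented $C$-algebra containing $C$, $e\in B$ is an idempotent, and $\alpha:B\to eBe$ is a homomorphism of $C$-algebras with $\alpha(1)=e$. For a $B$-module $T$, let $\Phi T$ be $eT$ with $B$ acting through $\alpha$, and set
$$\nu(T):=\inf\{j\ge0:\ \Phi^jT=0\}.$$
The functor $\Phi$ is exact. Hence if $T$ is an extension of $T'$ by $T''$, then $\nu(T)=\max\{\nu(T'),\nu(T'')\}$.
\end{defirem}

For a $C$-submodule $V$ of $B$, we write $V^2$ for the span of the products of two elements of $V$.

\begin{fact}\label{FactV}
Let $B$ be a finitely presented $C$-algebra containing $C$. After inverting a non-zero element of $C$, there is a finitely generated $C$-submodule $V\subseteq B$, containing $1$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The $C$-modules $V/C$ and $V^2/V$ are free.
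\item Let $\theta$ be a $C$-linear map from $V$ to a $C$-algebra. Suppose that $\theta(1)=1$, and that $\sum\theta(v_i)\theta(v_i')=0$ whenever $v_i,v_i'\in V$ satisfy $\sum v_iv_i'=0$. Then $\theta$ extends uniquely to an algebra homomorphism on $B$.
\end{enumerate}
\end{fact}
\begin{proof}
Take a finite presentation with relations of degree at most $m$, where $m\ge1$, and let $V$ be spanned by the words of length at most $m$. Part (i) holds after inverting one element, since $C$ is a principal ideal domain. For (ii), let $w$ be a word of length less than $m$ and $g$ a generator. The equality $w\cdot g-(wg)\cdot1=0$ gives $\theta(wg)=\theta(w)\theta(g)$. So $\theta$ takes each word of length at most $m$ to the product of the images of its letters. By linearity, the images of the generators satisfy the defining relations.
\end{proof}

\begin{definot}\label{DefD}
With $V$ as in Fact \ref{FactV}, set
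$$D:=\begin{pmatrix}C&0&0\\V&C&0\\V^2&V&C\end{pmatrix}\subseteq M_3(B),$$
with diagonal idempotents $\varepsilon_0,\varepsilon_1,\varepsilon_2$. For $v\in V$ and $i=1,2$, let $v^{(i)}$ be the copy of $v$ in $\varepsilon_iD\varepsilon_{i-1}$, and put $\sigma_i:=1^{(i)}$. For a $B$-module $T$, let $E(T)$ be the $D$-module of columns $T^3$. Define the right $D$-module
$$K:=\Coker(\varepsilon_0D\xrightarrow{\sigma_1}\varepsilon_1D)\oplus\Coker(\varepsilon_1D\xrightarrow{\sigma_2}\varepsilon_2D).$$
By Fact \ref{FactV}(i), both maps are split injective over $C$. So $K$ is $C$-free, and the two maps give a projective resolution of $K$ which remains one after base change to a residue field.
\end{definot}

\begin{fact}\label{FactE}
The functor $E$ is exact and fully faithful. A $D$-module $Y$ is isomorphic to some $E(T)$ if and only if $\sigma_i:\varepsilon_{i-1}Y\to\varepsilon_iY$ is bijective for $i=1,2$. In particular, such modules are closed under extensions.
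\end{fact}
\begin{proof}
Suppose that the $\sigma_i$ are bijective, and use them to identify the three modules $\varepsilon_iY$. Since $v^{(2)}\sigma_1=\sigma_2v^{(1)}$, the elements $v^{(1)}$ and $v^{(2)}$ act by the same operator $\theta(v)$. Fact \ref{FactV}(ii) extends $\theta$ to an action of $B$. A $D$-linear map $E(T)\to E(T')$ has three equal components, which commute with $V$ and hence with $B$. The remaining claims are clear.
\end{proof}

\subsection{A corner system with a parameter}

\begin{defi}\label{DefB}
Let $\mathbf B$ be the $k[q,q^{-1}]$-algebra with generators $x_1,x_2,y_1,y_2,e,h,w$ and $z_1^{\pm1},z_2^{\pm1}$, subject to the following relations, where $d:=h-1$ and $i,j\in\{1,2\}$:
\begin{gather}
y_ix_j=\delta_{ij}e,\qquad x_ie=x_i,\qquad ey_i=y_i,\label{R1}\\
hx_i=qx_ih,\qquad y_ih=qhy_i,\label{R2}\\
dw=wd=e,\qquad de=d,\label{R3}\\
z_1z_2=qz_2z_1,\qquad z_1\text{ and }z_2\text{ commute with }x_i,y_i,e,h,w.\label{R4}
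\end{gather}
\end{defi}

\begin{lem}\label{Alpha}
The element $e$ is idempotent, and there is a homomorphism of $k[q,q^{-1}]$-algebras $\alpha:\mathbf B\to e\mathbf Be$ with
$$\alpha(x_i)=ex_i,\quad\alpha(y_i)=y_ie,\quad\alpha(z_i^{\pm1})=ez_i^{\pm1},\quad\alpha(a)=y_1ax_1\ \text{ for }a\in\{e,h,w\}.$$
Moreover, $e$ commutes with $h$ and $\alpha(h)=qeh$.
\end{lem}
\begin{proof}
By \eqref{R3} we have $e^2=wde=e$ and $ed=dwd=de=d$. If an element $a$ commutes with $d$, then
$$ea=wad=wade=eae\qquad\text{and}\qquad ae=daw=edaw=eae,$$
so $a$ commutes with $e$. This applies to $h$. By \eqref{R2} it also applies to each $x_iy_j$.

The proposed images lie in $e\mathbf Be$ by \eqref{R1}. We check the relations in this ring, whose identity is $e$. Since $y_i=y_1x_1y_i$, we have
\begin{align*}
\alpha(y_i)\alpha(x_j)&=y_1(x_1y_i)ex_j=y_1ex_1y_ix_j=\delta_{ij}\alpha(e),\\
\alpha(x_i)\alpha(e)&=e(x_iy_1)ex_1=ex_iy_1x_1=\alpha(x_i),\\
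\alpha(e)\alpha(y_i)&=y_1e(x_1y_i)e=y_1x_1y_ie=\alpha(y_i).
\end{align*}
This gives \eqref{R1}. Next, $\alpha(h)=qy_1x_1h=qeh$, whence
$$\alpha(h)\alpha(x_i)=q^2ex_ih=q\alpha(x_i)\alpha(h),\qquad\alpha(y_i)\alpha(h)=q^2hy_ie=q\alpha(h)\alpha(y_i).$$
This gives \eqref{R2}. We have $\alpha(h)-e=y_1dx_1$. Also $(y_1ax_1)(y_1a'x_1)=y_1aa'x_1$ whenever one of $a,a'$ commutes with $x_1y_1$, as $d$ does. This gives \eqref{R3}. The relations \eqref{R4} are immediate.
\end{proof}

The next lemma contains everything that we need to know about $\mathbf B$-modules.

\begin{lem}\label{Modules}
Let $\kappa$ be a residue field of $k[q,q^{-1}]$.
\begin{enumerate}[\rm(i)]
\item If $T$ is a $\mathbf B$-module of finite dimension over $k$, then $\dim\Phi T\le\frac12\dim T$. So $\nu(T)<\infty$.
\item If $q$ is not a root of unity in $\kappa$, then $\mathbf B_\kappa$ has no non-zero finite dimensional module.
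\item If $q$ has order $n$ in $\kappa^\times$, then the largest value of $\nu$ on finite dimensional $\mathbf B_\kappa$-modules is $n$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The map $(x_1,x_2):(eT)^2\to T$ has the left inverse $(y_1,y_2)$.

(ii) Take determinants over $\kappa$ in $z_1z_2=qz_2z_1$.

(iii) Let $T$ be a finite dimensional $\mathbf B_\kappa$-module. The $\Phi^jT$ form a descending chain of subspaces of $T$. By Lemma \ref{Alpha}, the action of $h$ on $\Phi^jT$ is the restriction of the operator $q^jh$ on $T$. In particular, the action of $d$ on $\Phi^nT$ is the restriction of its action on $T$. This is injective, because $\Phi^nT\subseteq eT$ and $wd=e$. The relation $d(1-e)=0$ now shows that $e$ acts as the identity on the module $\Phi^nT$. So $\Phi^nT=0$ by (i).

For $0\le m<n$, let $T_m$ be the $\kappa$-space with basis the words of length at most $m$ in the letters $1,2$, including the empty word. Define operators as follows.
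\begin{itemize}
\item $x_i$ prefixes the letter $i$ to words of length less than $m$, and kills those of length $m$.
\item $y_i$ deletes the first letter of a word that begins with $i$, and kills the other words.
\item $e$ is the projection onto the words of length less than $m$.
\item $h$ multiplies words of length $r$ by $q^{r-m}$.
\item $w$ multiplies words of length $r<m$ by $(q^{r-m}-1)^{-1}$, and kills those of length $m$.
\end{itemize}
Then \eqref{R1}--\eqref{R3} hold. Let $z_1$ and $z_2$ act on $\kappa^n$ by ${\rm diag}(1,q,\dots,q^{n-1})$ and by the cyclic shift of the basis, so that $z_1z_2=qz_2z_1$. This makes $T_m\otimes_\kappa\kappa^n$ a $\mathbf B_\kappa$-module. The formulas for $\alpha$ show that $\Phi$ takes it to $T_{m-1}\otimes_\kappa\kappa^n$, where $T_{-1}:=0$. Thus $\nu(T_{n-1}\otimes_\kappa\kappa^n)=n$.
\end{proof}

By (iii), the kernel of $k[q,q^{-1}]\to\mathbf B$ lies in infinitely many maximal ideals, so it is zero. Therefore $(\mathbf B,e,\alpha)$ is a corner system over $k[q,q^{-1}]$. Counting $q^{\pm1}$ among the generators, it is also a corner system over $k$.

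\subsection{Realization by a complex of bimodules}

Let $(B,e,\alpha)$ be a corner system over $C$ for which $V$ has been chosen as in Fact \ref{FactV}. The following proposition is the input for Subsection \ref{SubTest}.

\begin{prop}\label{Realization}
There are integers $0\le c<l$ and a complex $P$ of $D$-bimodules, concentrated in degrees $0,\dots,l$, whose terms are finitely generated projective right $D$-modules, such that for every $B$-module $T$
$$H_n\big(P\otimes_DE(T)\big)\cong\begin{cases}E(\Phi T),&n=c,\ c+1,\\0,&\text{otherwise.}\end{cases}$$
\end{prop}
\begin{proof}
Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated projective right $D$-modules. Let $\mathcal Q$ be its Verdier quotient by the thick subcategory generated by the cones of $\sigma_1$ and $\sigma_2$. Call a morphism of $\mathcal K$ a \emph{denominator} if its cone lies in that subcategory. We use two consequences of the calculus of fractions \cite[Chapter II, \S2]{V}. First, finitely many morphisms of $\mathcal Q$ with the same target can be written as $s^{-1}f_i$, with $f_i$ in $\mathcal K$ and one denominator $s$. Second, if a morphism $f$ of $\mathcal K$ vanishes in $\mathcal Q$, then $sf=0$ in $\mathcal K$ for some denominator $s$.

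\textbf{Step 1: an action of $B$ in $\mathcal Q$.} Put $U:=\varepsilon_0D$ and $\theta(v):=\sigma_1^{-1}v^{(1)}\in\End_{\mathcal Q}(U)$ for $v\in V$. From $v^{(1)}\sigma_1^{-1}=\sigma_2^{-1}v^{(2)}$ we get $\theta(v)\theta(v')=\sigma_1^{-1}\sigma_2^{-1}v^{(2)}v'^{(1)}$. So $\theta$ extends to a homomorphism $B\to\End_{\mathcal Q}(U)$ by Fact \ref{FactV}(ii). For a $B$-module $T$, the functors $H_n(-\otimes_DE(T))$ invert denominators and therefore factor through $\mathcal Q$. They take $U$ to $T$, placed in degree zero, and $\theta(b)$ to the action of $b$.

Let $Z$ be a cone of $1-\theta(e)$ in $\mathcal Q$. By \cite[Theorem 1.5]{BS}, the idempotent completion of $\mathcal Q$ is triangulated and the embedding of $\mathcal Q$ in it is exact and fully faithful. There $\theta(e)$ has an image $U'$, and $Z\cong U'\oplus U'[1]$. Let $B$ act on $U'$ through $\theta\alpha$, and diagonally on the sum. We obtain a homomorphism $\psi:B\to\End_{\mathcal Q}(Z)$. The functors $H_n(-\otimes_DE(T))$ extend additively to the idempotent completion. Hence, with $B$ acting through $\psi$,
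\begin{equation}\label{HZ}
H_n\big(Z\otimes_DE(T)\big)\cong\Phi T\ \text{ for }n=0,1,\qquad H_n\big(Z\otimes_DE(T)\big)=0\ \text{ otherwise.}
\end{equation}

\textbf{Step 2: lifting to $\mathcal K$.} Applying the first consequence above to a basis of $V$, twice, we find denominators $s_1:Z\to Z^1$ and $s_2:Z\to Z^2$ and chain maps
$$a:V\otimes Z\to Z^1,\qquad b:V\otimes Z^1\to Z^2,$$
such that $a(v\otimes-)=s_1\psi(v)$ and $b(v\otimes-)=s_2\psi(v)s_1^{-1}$ in $\mathcal Q$. Let $R$ be the kernel of the multiplication $V\otimes V\to V^2$. It is a free direct summand of $V\otimes V$. The restriction of $b(1\otimes a)$ to $R\otimes Z$ vanishes in $\mathcal Q$, because $\psi$ is a homomorphism. After composing $b$ and $s_2$ with a further denominator, this restriction is null-homotopic.

\textbf{Step 3: making the relations strict.} For a complex $Y$, let $\iota:Y\to I(Y)$ be the embedding in the cone of the identity of $Y$. It is split in each degree, $I(Y)$ is contractible, and each null-homotopic chain map on $Y$ extends to $I(Y)$. Set
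$$P^0:=Z,\qquad P^1:=Z^1\oplus I(V\otimes Z),\qquad Z':=Z^2\oplus I(V\otimes P^1).$$
Extend $b$ by zero to $V\otimes P^1$, and put $a':=(a,\iota):V\otimes P^0\to P^1$ and $b':=(b,\iota):V\otimes P^1\to Z'$. The restriction $\rho:R\otimes Z\to Z'$ of $b'(1\otimes a')$ is null-homotopic, and split injective in each degree. Extend it to a chain map $\rho':I(R\otimes Z)\to Z'$, and let $\pi:I(R\otimes Z)\to Y$ be the quotient by $R\otimes Z$. Then
$$(\rho',\iota\pi):I(R\otimes Z)\longrightarrow Z'\oplus I(Y)$$
is split injective in each degree, being triangular with split injective diagonal entries. Let $P^2$ be its cokernel. The terms of $P^2$ are projective, and $Z'\to P^2$ is a homotopy equivalence whose composite with $\rho$ is zero.

Consequently $a'$ and $b'$ make $P^0\oplus P^1\oplus P^2$ a complex of $D$-bimodules. In $\mathcal Q$ the three summands are identified with $Z$ in such a way that $v^{(1)}$ and $v^{(2)}$ become $\psi(v)$. By \eqref{HZ}, a suitable shift of this complex has the required properties.
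\end{proof}

\begin{cor}\label{TwoColumns}
Let $Y$ be a bounded below complex of $D$-modules with $H_n(Y)\cong E(T_n)$ for all $n$. Then $H_n(P\otimes_DY)\cong E(T'_n)$, where $T_n'$ fits into an exact sequence
$$0\to\Phi T_{n-c}\to T_n'\to\Phi T_{n-c-1}\to0.$$
\end{cor}
\begin{proof}
The spectral sequence of $D$-modules $H_p(P\otimes_DH_m(Y))\Rightarrow H_{p+m}(P\otimes_DY)$ has non-zero terms only for $p=c,c+1$ on its second page. So it degenerates, and Fact \ref{FactE} applies.
\end{proof}

\begin{rem}\label{Credits}
Encoding a finitely presented algebra in a triangular algebra, as in Definition \ref{DefD}, is due to Neeman, Ranicki and Schofield \cite{NRS}. The following plan for producing large finite projective dimensions comes from \cite{O3}, which we cite from memory: iterate a corner functor, lift it from a Verdier quotient, and convert the resulting complex into a trivial extension in two steps. Proposition \ref{Realization}, the algebra $\Lambda^\circ$ below and Theorem \ref{Dichotomy}(iii) follow that plan, although no result of \cite{O3} is assumed. For homological dimensions over trivial extensions see \cite{MY}. The vertex adjoined in Definition \ref{DefNode} is a node in the sense of Mart\'{\i}nez-Villa \cite{MV}, and Cummings \cite{Cu} enlarged algebras in a related way to make one finitistic dimension vanish. Subsection \ref{SubSheaf} is a relative form of Beilinson's construction \cite{Be}. To our knowledge, the system $\mathbf B$, parts (i) and (ii) of Theorem \ref{Dichotomy}, and the results of Subsections \ref{SubSpec} and \ref{SubMain} are new.
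\end{rem}

\section{Test modules and finitistic dimension}

The goal of this section is Theorem \ref{Dichotomy}, which describes all pairs of modules with eventually vanishing Tor over an algebra attached to a corner system. Question \ref{QFindim} is answered in Corollary \ref{OneSided}.

\subsection{Preliminaries}

\begin{defirem}\label{DefT}
Let $A$ be a finite dimensional algebra, $N$ a right $A$-module and $M$ a left $A$-module. Set
$$t_A(N,M):=\sup\{i:\ \Tor_i^A(N,M)\ne0\},$$
with $\sup\emptyset=-\infty$. As in \cite{CDT,T}, we call $M$ a \emph{test module} if $t_A(N,M)<\infty$ implies $\pd N<\infty$.

Vector space duality gives $\Ext_A^i(M,N^*)\cong\Tor_i^A(N,M)^*\cong\Ext^i_{A^{\rm op}}(N,M^*)$. Consider the pairs with $t_A(N,M)<\infty$. Then $A$ satisfies (AC) exactly when $t_A(N,M)$ is bounded above on these pairs in terms of $M$. Likewise, $A^{\rm op}$ satisfies (AC) exactly when it is bounded above in terms of $N$, and (UAC) means that it is bounded above by a constant.
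\end{defirem}

\begin{defi}\label{DefNode}
Let $A$ be an algebra over a commutative ring $F$, $H$ a right $A$-module and $G$ a left $A$-module. View $H$ as an $(F,A)$-bimodule, $G$ as an $(A,F)$-bimodule and $F$ as an $(F,F)$-bimodule. Define the trivial extension
$$A[H,G]:=(A\times F)\ltimes(H\oplus G\oplus F).$$
We write $u:=(0,1)\in A\times F$ and $f:=1-u$, and $S_u$ for the quotient $F$, regarded as a module on either side. Modules over $A$ are regarded as modules over $A[H,G]$ through the projection onto $A$.
\end{defi}

The next lemma is applied twice, in Theorem \ref{Dichotomy} and in Corollary \ref{Main}.

\begin{lem}\label{Node}
Suppose that $F$ is a field and that $A,H,G$ are finite dimensional. Let $M$ be a left and $N$ a right module over $A':=A[H,G]$.
\begin{enumerate}[\rm(i)]
\item The syzygy of $S_u$ is $G\oplus S_u$ on the left and $H\oplus S_u$ on the right.
\item If $\Tor_n^{A'}(S_u,M)\ne0$ for some $n\ge1$, then $G\oplus S_u$ is a direct summand of $\Omega^mM$ for all $m>n$. If moreover $t_{A'}(N,M)<\infty$, then $\Tor^{A'}_{>0}(N,G\oplus S_u)=0$.
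\item Let $N_0$ be a right $A$-module with $\Tor^A_{>0}(N_0,G)=0$. Then
$$\Tor_i^{A'}(N_0\otimes_AfA',M)\cong\Tor_i^A(N_0,fM)\quad\text{for all }i.$$
\item If $\Tor^{A'}_{>0}(N,S_u)=0$, then $N_0:=(\Omega N)f$ satisfies $\Tor_{>0}^A(N_0,G)=0$ and $\Omega N\cong N_0\otimes_AfA'$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\mathfrak r:=\rad A'$. Then $\mathfrak ru=G\oplus F$ and $u\mathfrak r=H\oplus F$. This proves (i), and it shows that $\mathfrak ru\mathfrak r=0$.

(ii) By hypothesis there is $y\in u\Omega^nM$ outside $\mathfrak r\Omega^nM$. Since $\Omega^nM$ lies in the radical of a projective module, the equality $\mathfrak ru\mathfrak r=0$ gives $\mathfrak ry=0$. Thus $y$ spans a copy of $S_u$ that is not in the radical of $\Omega^nM$, and so is a direct summand. The first claim now follows from (i). Consequently, for $i\ge1$, the space $\Tor_i^{A'}(N,G\oplus S_u)$ is a summand of $\Tor^{A'}_{i+m}(N,M)$ for every $m>n$. This gives the second claim.

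(iii) We have $fA'f=A$, and $fA'=A\oplus G$ as left $A$-modules. If $Q$ is a projective resolution of $N_0$, then $Q\otimes_AfA'$ is therefore a projective resolution of $N_0\otimes_AfA'$. Its tensor product with $M$ is $Q\otimes_AfM$.

(iv) No term of the minimal resolution of $\Omega N$ has a summand $uA'$. So this resolution has the form $Q\otimes_AfA'$ for a complex $Q$ of projective right $A$-modules. As a complex of vector spaces it is $Q\oplus(Q\otimes_AG)$. Hence $Q$ resolves $N_0$, and $Q\otimes_AG$ is exact in positive degrees.
\end{proof}

\subsection{Algebras with many test modules}\label{SubTest}

We keep the corner system of Proposition \ref{Realization} and the resulting $P$, $c$ and $l$.

\begin{definot}\label{DefLambda}
Let $\Pi$ be the path algebra over $C$ of the quiver $l\to l-1\to\cdots\to0$, modulo all paths of length two. Denote its vertex idempotents by $\eta_j$, and put $D':=D\otimes\Pi$. A $D'$-module is a complex of $D$-modules in degrees $0,\dots,l$. In particular $P$ defines a $(D',D)$-bimodule $\widehat P$, which is projective on the right.

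Let $J$ be the $(D,D')$-bimodule $D\otimes C$, where $C$ is the right $\Pi$-module of rank one at the vertex $0$. Left multiplication by the arrows gives a resolution
$$0\to D\otimes\eta_l\Pi\to\cdots\to D\otimes\eta_0\Pi\to J\to0.$$
So $J$ has projective dimension at most $l$ over $D'$, and $J\Lt_{D'}-$ takes a $D'$-module to the complex that it represents. Hence, for bounded below complexes $Y$ of $D$-modules,
\begin{equation}\label{Total}
J\Lt_{D'}(\widehat P\otimes_DY)\simeq P\otimes_DY.
\end{equation}
The same statements hold after base change to a residue field.

The \emph{vertices} of $D\times D'$ are the idempotents $\varepsilon_i$ and $\varepsilon_i\otimes\eta_j$. Let $S$ be the sum of the left modules of rank one over $C$ at all these vertices. Set
$$\Lambda^\circ:=(D\times D')\ltimes(\widehat P\oplus J),\qquad\Lambda:=\Lambda^\circ[K,S],$$
where $\widehat P\oplus J$ acts as zero on $K$ and on $S$. Equivalently,
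$$\Lambda=\Delta\ltimes X,\qquad\Delta:=D\times D'\times C,\qquad X:=\widehat P\oplus J\oplus K\oplus S\oplus C.$$
The algebra $\Lambda$ is free of finite rank over $C$. For each residue field $\kappa$, the algebra $\Delta_\kappa$ has finite global dimension, since its quiver has no oriented cycle. Every simple $\Lambda_\kappa$-module is a summand of $S_\kappa\oplus S_u$.
\end{definot}

\begin{thm}\label{Dichotomy}
Let $\kappa$ be a residue field of $C$. Suppose that $\nu(T)<\infty$ for each finite dimensional $B_\kappa$-module $T$.
\begin{enumerate}[\rm(i)]
\item Every $\Lambda_\kappa$-module $M$ of infinite projective dimension is a test module. More precisely, if $t_{\Lambda_\kappa}(N,M)<\infty$ then $N$ is projective.
\item If $\nu$ is bounded on the finite dimensional $B_\kappa$-modules, then $\findim\Lambda_\kappa<\infty$.
\item For each non-zero finite dimensional $B_\kappa$-module $T$, we have
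$$2\nu(T)-2\le\pd_{\Lambda_\kappa}E(T)<\infty,$$
where $\Lambda_\kappa$ acts through its quotient $D_\kappa$.
\end{enumerate}
\end{thm}
\begin{proof}
We work over $\kappa$ and omit the subscript. Let $M$ be a $\Lambda$-module with minimal projective resolution $Q$, and put $W:=\Delta\otimes_\Lambda Q$. This is a complex of projective $\Delta$-modules. It has components $W_D$, $W_{D'}$ and $W_u$, and $H_n(W_u)=\Tor_n^\Lambda(S_u,M)$. The exact sequence $0\to X\otimes_\Delta W\to Q\to W\to0$ gives a triangle
\begin{equation}\label{Triangle}
M\longrightarrow W\longrightarrow(X\otimes_\Delta W)[1]\longrightarrow M[1]
\end{equation}
in the derived category of $\Delta$. We have $H_n(W)=\Tor_n^\Lambda(\Delta,M)$ and $(\Lambda/\rad\Lambda)\otimes_\Lambda Q=(\Delta/\rad\Delta)\otimes_\Delta W$. Writing $\sup W$ for the supremum of the degrees of non-zero homology, we get
\begin{equation}\label{PdBounds}
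\sup W\le\pd M\le\sup W+\gldim\Delta.
\end{equation}

(i) and (ii) If $H_n(W_u)\ne0$ for some $n\ge1$, then Lemma \ref{Node}(ii) shows that $\pd M=\infty$. It also shows that each $N$ with $t_\Lambda(N,M)<\infty$ has $\Tor_1^\Lambda(N,S\oplus S_u)=0$, and so is projective. We may therefore assume that $H_n(W_u)=0$ for all $n\ge1$. It remains to prove that $\pd M$ is finite, with a bound independent of $M$ when $\nu$ is bounded.

The component of $X\otimes_\Delta W$ at $u$ is $(K\otimes_DW_D)\oplus W_u$. So \eqref{Triangle} gives $H_n(K\otimes_DW_D)=0$ for $n\ge1$. By the resolution of $K$ in Definition \ref{DefD}, both $\sigma_1$ and $\sigma_2$ act bijectively on $H_n(W_D)$ for $n\ge1$. By Fact \ref{FactE}, there are finite dimensional $B$-modules $T_n$ with
$$H_n(W_D)\cong E(T_n)\qquad(n\ge1).$$

The other two components of $X\otimes_\Delta W$ are $J\otimes_{D'}W_{D'}$ and $\widehat P\otimes_DW_D$, apart from the summand $S\otimes_\kappa W_u$, whose homology lies in degree zero. Projecting this summand away, we obtain from \eqref{Triangle} two morphisms
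\begin{equation}\label{TwoMaps}
W_D\to(J\otimes_{D'}W_{D'})[1],\qquad W_{D'}\to(\widehat P\otimes_DW_D)[1],
\end{equation}
whose homotopy fibers have homology only in degrees $0$ and $1$. Apply $(J\Lt_{D'}-)[1]$ to the second and compose with the first. In view of \eqref{Total}, this gives a morphism $W_D\to(P\otimes_DW_D)[2]$ whose homotopy fiber has no homology above degree $l+2$. Moreover, $P\otimes_DH_0(W_D)$ has no homology above degree $l$. Thus, with $L:=l+3$,
$$H_n(W_D)\cong H_{n-2}\big(P\otimes_D\tau_{\ge1}W_D\big)\qquad(n>L).$$
Corollary \ref{TwoColumns} and Definition and Remark \ref{Corner} now yield
$$\nu(T_n)\le\max\{\nu(T_{n-c-2})-1,\ \nu(T_{n-c-3})-1,\ 0\}\qquad(n>L).$$
The two indices on the right are greater than $n-L$, because $c<l$. Put $\nu_0:=\max\{\nu(T_1),\dots,\nu(T_L)\}$, which is finite by hypothesis. Induction on $n$ shows that $\nu(T_n)\le\max\{\nu_0-j,0\}$ whenever $j\ge0$ and $n>jL$. Hence $\sup W_D\le\nu_0L$. The second morphism in \eqref{TwoMaps} then gives $\sup W_{D'}\le\nu_0L+1$. By \eqref{PdBounds},
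$$\pd M\le\nu_0L+1+\gldim\Delta.$$
This proves (i) and (ii).

(iii) Let $M=E(T)$. Since $XM=0$, the truncation $W\to H_0(W)=M$ is a left inverse of the first map in \eqref{Triangle}. Thus $W\simeq M\oplus\Psi W$, where $\Psi:=(X\Lt_\Delta-)[1]$. The complex $\Psi^jW$ has no homology below degree $j$, so iteration gives
$$H_n(W)\cong\bigoplus_{j\ge0}H_n(\Psi^jM).$$
Let $Y$ be a bounded complex of $D$-modules whose homology modules are in the image of $E$. Then $K\Lt_DY\simeq0$. So $\Psi Y\simeq(\widehat P\otimes_DY)[1]$, and $\Psi^2Y\simeq(P\otimes_DY)[2]$ by \eqref{Total}. By Corollary \ref{TwoColumns} and induction, $\Psi^{2j}M$ is a bounded complex of $D$-modules with the following properties.
\begin{itemize}
\item Each of its homology modules is $E(T')$ for some $T'$ with $\nu(T')\le\max\{\nu(T)-j,0\}$.
\item Its homology vanishes below degree $j(c+2)$, and is $E(\Phi^jT)$ in that degree.
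\end{itemize}
The first property, for $j=\nu(T)$, shows that $\sup W<\infty$. The second, for $j=\nu(T)-1$, shows that $\sup W\ge2\nu(T)-2$. Now apply \eqref{PdBounds}.
\end{proof}

\subsection{The questions on finitistic dimension and symmetry}

We can now answer Question \ref{QFindim}.

\begin{cor}\label{OneSided}
Over every field $k$, there is a finite dimensional algebra $\Lambda$ satisfying {\rm(AC)} such that:
\begin{enumerate}[\rm(i)]
\item $\findim\Lambda=\infty$;
\item $\Lambda^{\rm op}$ does not satisfy {\rm(AC)};
\item $\Lambda\otimes_kD^{\rm op}$ does not satisfy {\rm(AC)}, for some finite dimensional algebra $D$ with $\gldim D\le2$.
\end{enumerate}
\end{cor}
\begin{proof}
Regard $(\mathbf B,e,\alpha)$ as a corner system over $C=k$, and let $D$ and $\Lambda$ be the associated algebras. Theorem \ref{Dichotomy} applies by Lemma \ref{Modules}(i). Suppose that $t_\Lambda(N,M)<\infty$. If $\pd M<\infty$, then $t_\Lambda(N,M)\le\pd M$. Otherwise $N$ is projective, and $t_\Lambda(N,M)\le0$. So $\Lambda$ satisfies (AC).

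An algebraic closure of $k$ contains roots of unity of arbitrarily large order. By Lemma \ref{Modules}(iii) and Theorem \ref{Dichotomy}(iii), the numbers $\pd_\Lambda E(T)$ are therefore finite and unbounded, as $T$ runs over the non-zero finite dimensional $\mathbf B$-modules. This is (i). These numbers equal $t_\Lambda(N,E(T))$ for the fixed right module $N:=\Lambda/\rad\Lambda$, which gives (ii).

For (iii) we use Auslander's bimodule argument. The algebra $D$ is triangular with three vertices, so $\gldim D\le2$. View $D$ as a $(\Lambda,D)$-bimodule. Then
$$\big(N\otimes_kE(T)\big)\Lt_{\Lambda\otimes_kD^{\rm op}}D\simeq N\Lt_\Lambda D\Lt_DE(T)\simeq N\Lt_\Lambda E(T).$$
So the fixed module $D$ over $\Lambda\otimes_kD^{\rm op}$ admits no bound as in (AC).
\end{proof}

\section{Auslander's condition on both sides}

The algebra of Corollary \ref{OneSided} already fails (UAC), but it satisfies (AC) on one side only. In this section we treat $q$ as a parameter, and obtain an example that satisfies (AC) on both sides.

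\subsection{Preliminaries}\label{SubSheaf}

Regard $(\mathbf B,e,\alpha)$ as a corner system over $k[q,q^{-1}]$, and pass to a localization $C$ as in Fact \ref{FactV}. Let $\Lambda$ be the $C$-algebra of Definition \ref{DefLambda}. View $\Spec C$ as an open subset of $\PP:=\mathbb P^1_k$. Its complement $\Sigma$ is finite and non-empty. By a \emph{point} we mean a closed point $x$, with residue field $\kappa(x)$.

The algebra $\Lambda$ has a non-negative grading whose degree zero part is spanned by the vertices of $D\times D'$ and by $u$. Indeed, give these idempotents the weights $\omega(\varepsilon_i)=i$, $\omega(\varepsilon_i\otimes\eta_j)=i-j$ and $\omega(u)=0$. For two of them, $\varepsilon$ and $\varepsilon'$, put $\varepsilon\Delta\varepsilon'$ in degree $\omega(\varepsilon)-\omega(\varepsilon')$ and $\varepsilon X\varepsilon'$ in degree $\omega(\varepsilon)-\omega(\varepsilon')+l+3$.

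\begin{definot}
Choose a $C$-basis of $\Lambda$ consisting of these idempotents and of homogeneous elements of positive degree, each lying in some $\varepsilon\Lambda\varepsilon'$. Write $|b|$ for the degree of a basis element $b$. Let $\Theta$ be an effective divisor, supported on $\Sigma$, which bounds the poles of all the structure constants. Since $(m+n)^2\ge m^2+n^2+1$ for $m,n\ge1$, the subsheaf
$$\mathcal A:=\bigoplus_b\cO(|b|^2\Theta)\,b$$
of the constant sheaf $\Lambda\otimes_Ck(q)$ is a graded $\cO$-algebra on $\PP$ extending $\Lambda$. Set
$$\cE:=\mathcal A\otimes_{\cO}\mathcal End\big(\cO\oplus\cO(1)\big),\qquad A:=H^0(\PP,\cE).$$
Then $A$ is a finite dimensional $k$-algebra. As $\cE$ is a sum of line bundles of degree at least $-1$, we have $H^1(\PP,\cE)=0$.

For a point $x$, put $\cE(x):=\cE\otimes_{\cO}\kappa(x)$ and $S_x:=\cE(x)/\rad\cE(x)$. Modules over $\cE(x)$ are regarded as $A$-modules by restriction. The quotient $\mathcal S$ of $\cE$ by its nilpotent ideal of elements of positive degree is a vector bundle, and $\mathcal S\otimes_{\cO}\kappa(x)=S_x$ for every $x$.

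For an $A$-module $M$ with minimal projective resolution $Q$, set
$$\widetilde M:=\cE\otimes_AQ,\qquad M(x):=\cE(x)\otimes_AQ=\widetilde M\otimes_{\cO}\kappa(x).$$
We use the same notation for right modules.
\end{definot}

\begin{rem}\label{Fibers}
For $x\in\Spec C$ we have $\cE(x)\cong M_2(\Lambda_{\kappa(x)})$. So Lemma \ref{Modules}, Theorem \ref{Dichotomy} and Morita equivalence give the following.
\begin{enumerate}[\rm(i)]
\item If $t_{\cE(x)}(N,M)<\infty$ and $N$ is not projective, then $\pd M<\infty$.
\item The number $\phi(x):=\findim\cE(x)$ is finite.
\item If $q$ has order $n$ in $\kappa(x)^\times$, then $\phi(x)\ge2n-2$. As $\Sigma$ is finite, $\phi$ is unbounded on $\Spec C$.
\end{enumerate}
\end{rem}

\begin{fact}\label{FactSheaf}
Let $M$ be a left and $N$ a right $A$-module. Write $\cH_n$ for the homology sheaves of the complex of vector bundles $\cC:=\widetilde N\otimes_{\cE}\widetilde M$.
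\begin{enumerate}[\rm(i)]
\item There are exact sequences $0\to H^1(\PP,\cH_{n+1})\to\Tor_n^A(N,M)\to H^0(\PP,\cH_n)\to0$.
\item The homology of $\widetilde M$ lies in degrees $0$ and $1$, and that of each $M(x)$ lies in degrees $0$, $1$ and $2$.
\item If $M$ is an $\cE(x)$-module, then $\widetilde M$ is quasi-isomorphic to the skyscraper sheaf $M$ at $x$.
\end{enumerate}
Parts {\rm(ii)} and {\rm(iii)} also hold for right modules.
\end{fact}
\begin{proof}
(i) The terms of $\cC$ are summands of finite sums of copies of $\cE$, so they have no $H^1$. The complex $H^0(\PP,\cC)$ is the tensor product over $A$ of the resolutions of $N$ and $M$. Hence the hypercohomology of $\cC$ is $\Tor^A(N,M)$. Computing it with a cover by two affine charts gives the stated sequences.

(ii) By Morita equivalence, a coherent left or right $\cE$-module has the form $\cG\oplus\cG(1)$ as an $\cO$-module. If it has no cohomology, then the rank $\chi(\cG(1))-\chi(\cG)$ of $\cG$ is zero. In that case $\cG$ is a torsion sheaf without sections, so it is zero. Now apply (i) with $N=A$. For $n\ge2$, the $n$-th homology sheaf of $\widetilde M$ has no cohomology, and hence vanishes. The claim on $M(x)$ follows because $\kappa(x)$ has flat dimension one over $\cO$.

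(iii) The natural $\cE$-linear map from $\widetilde M$ to the skyscraper sheaf is an isomorphism on hypercohomology. The exact sequences of (i), formed for its cone, show that the homology sheaves of the cone have no cohomology. So they vanish, as in (ii).
\end{proof}

\subsection{Specialization and vanishing of Tor}\label{SubSpec}

For an $A$-module $M$ and $n\ge2$, set
$$U_n(M):=\{x:\ \Tor^A_{n+1}(S_x,M)=0\}.$$
Define $U_n(N)$ in the same way for a right module $N$. The next lemma shows that one vanishing at one point controls all higher degrees at almost all points. In this it resembles the uniform annihilator of \cite{T}.

\begin{lem}\label{Open}
Let $M$ be an $A$-module and $n\ge2$.
\begin{enumerate}[\rm(i)]
\item The set $U_n(M)$ is empty or cofinite.
\item The hard truncation $M(x)_{\ge n}$ is a shifted projective resolution of $\cE(x)\otimes_A\Omega^nM$. This $\cE(x)$-module is projective if and only if $x\in U_n(M)$.
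\item If $x\in U_n(M)$, then $M(x)$ is homotopy equivalent to a complex of projective modules in degrees $0,\dots,n$. In particular, $U_n(M)\subseteq U_{n+1}(M)$.
\end{enumerate}
The same holds for right modules.
\end{lem}
\begin{proof}
Let $Q$ be the minimal resolution of $M$. The fiber at $x$ of the complex of vector bundles $\mathcal S\otimes_AQ$ computes $\Tor^A(S_x,M)$. Exactness of the fiber in a given degree is an open condition, which proves (i). The first claim of (ii) follows from Fact \ref{FactSheaf}(ii). It gives
$$\Tor^A_{n+1}(S_x,M)\cong\Tor_1^{\cE(x)}\big(S_x,\cE(x)\otimes_A\Omega^nM\big),$$
and the second claim follows. Part (iii) follows from (ii) by soft truncation.
\end{proof}

Define the left $A$-module
$$G:=\bigoplus_{x\in\Sigma}S_x.$$

\begin{prop}\label{Bounds}
One can assign an integer $b(M)$ to each left $A$-module $M$, and an integer $b'(N)$ to each right $A$-module $N$ with $\Tor^A_{>0}(N,G)=0$, so that for all such $M$ and $N$,
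$$t_A(N,M)<\infty\quad\Longrightarrow\quad t_A(N,M)\le\min\{b(M),b'(N)\}.$$
\end{prop}
\begin{proof}
By Lemma \ref{Open}, the sets $U_n(M)$ form an ascending chain of empty or cofinite sets. So the chain stabilizes, say at $n(M)\ge2$. The hypothesis on $N$ gives $\Sigma\subseteq U_2(N)$. Hence the set $F_N$ of points outside $U_2(N)$ is a finite subset of $\Spec C$. Using Remark \ref{Fibers}(ii), put
$$b(M):=n(M)+2,\qquad b'(N):=4+\max\big(\{0\}\cup\{\phi(x):x\in F_N\}\big).$$

Assume that $t_A(N,M)<\infty$, and let $\cC$ and $\cH_n$ be as in Fact \ref{FactSheaf}. Let $t_x$ be the supremum of the degrees in which
$$\cC\otimes_{\cO}\kappa(x)=N(x)\otimes_{\cE(x)}M(x)$$
has non-zero homology. By Lemma \ref{Open}(iii) and Fact \ref{FactSheaf}(ii),
\begin{equation}\label{Local}
t_x\le n+2\qquad\text{whenever }x\in U_n(M)\cup U_n(N).
\end{equation}
Over the discrete valuation ring at $x$ we have the universal coefficient sequences
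\begin{equation}\label{UCT}
0\to\cH_n\otimes_{\cO}\kappa(x)\to H_n\big(\cC\otimes_{\cO}\kappa(x)\big)\to\Tor_1^{\cO}\big(\cH_{n-1},\kappa(x)\big)\to0.
\end{equation}
So $\cH_n$ vanishes at $x$ for $n>t_x$, by Nakayama's lemma. By Fact \ref{FactSheaf}(i), it suffices to prove that $t_x\le\min\{b(M),b'(N)\}$ for every point $x$.

If $x\notin F_N$, then $t_x\le4$ by \eqref{Local}, as required. It follows that \emph{all} the sheaves $\cH_n$ with $n>4$ are supported on the one finite set $F_N$. A sheaf with finite support and no sections is zero. Since $t_A(N,M)<\infty$, Fact \ref{FactSheaf}(i) therefore shows that $\cH_n=0$ for $n\gg0$. By \eqref{UCT}, we get $t_x<\infty$ for every $x$.

Now let $x\in F_N$, and put $N':=\Omega^2N\otimes_A\cE(x)$ and $M':=\cE(x)\otimes_A\Omega^2M$. By Lemma \ref{Open}(ii), the complexes $N(x)$ and $M(x)$ differ from $N'[2]$ and $M'[2]$ by bounded complexes of projective modules. Hence $t_{\cE(x)}(N',M')<\infty$. The module $N'$ is not projective, because $x\notin U_2(N)$. By Remark \ref{Fibers}(i), $M'$ has finite projective dimension, and so $\pd M'\le\phi(x)$. Thus
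$$x\in U_{\phi(x)+2}(M)\subseteq U_{n(M)}(M).$$
By \eqref{Local}, this gives both $t_x\le\phi(x)+4\le b'(N)$ and $t_x\le b(M)$.
\end{proof}

The bounds in Proposition \ref{Bounds} cannot be replaced by a constant.

\begin{lem}\label{Unbounded}
Let $x$ be a point of $\Spec C$, and let $M$ be a non-zero $\cE(x)$-module of finite projective dimension $p$. Then $\Tor_i^A(S_x,G)=0$ for all $i$, and $t_A(S_x,M)=p+1$.
\end{lem}
\begin{proof}
By Fact \ref{FactSheaf}(iii), the complex $\widetilde G$ is exact outside $\Sigma$. So $G(x)$ is an exact bounded below complex of projective modules, and $S_x\Lt_AG=S_x\otimes_{\cE(x)}G(x)$ is exact.

The same fact gives $M(x)\simeq M\Lt_{\cO}\kappa(x)$. Its homology is $M$ in each of the degrees $0$ and $1$, and zero elsewhere. So there is a triangle $M[1]\to M(x)\to M\to M[2]$ over $\cE(x)$. Applying $S_x\Lt_{\cE(x)}-$, we get exact sequences
$$\Tor_{i+1}^{\cE(x)}(S_x,M)\to\Tor_{i-1}^{\cE(x)}(S_x,M)\to\Tor_i^A(S_x,M)\to\Tor_i^{\cE(x)}(S_x,M).$$
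Thus $\Tor_i^A(S_x,M)$ is non-zero for $i=p+1$, and zero for $i>p+1$.
\end{proof}

\subsection{The Christensen and Holm question}\label{SubMain}

It remains to make the hypothesis on $N$ in Proposition \ref{Bounds} automatic. A second use of Lemma \ref{Node} does this, and answers Question \ref{QUniform}.

\begin{cor}\label{Main}
Over every field $k$, there is a finite dimensional algebra $\Gamma$ such that both $\Gamma$ and $\Gamma^{\rm op}$ satisfy {\rm(AC)}, while neither satisfies {\rm(UAC)}.
\end{cor}
\begin{proof}
Set $\Gamma:=A[A/\rad A,\,G]$, formed over $k$. We use the criteria of Definition and Remark \ref{DefT}.

Let $N$ be a right and $M$ a left $\Gamma$-module with $2\le t_\Gamma(N,M)<\infty$. Then $M$ is not projective, so some simple right module has non-zero $\Tor_1$ with $M$. By Lemma \ref{Node}(i), every simple right $\Gamma$-module is a summand of the syzygy of $S_u$. Hence $\Tor_2^\Gamma(S_u,M)\ne0$, and Lemma \ref{Node}(ii) gives $\Tor^\Gamma_{>0}(N,S_u)=0$. By parts (iv) and (iii) of that lemma, the right $A$-module $N_0:=(\Omega N)f$ satisfies $\Tor^A_{>0}(N_0,G)=0$ and
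$$t_A(N_0,fM)=t_\Gamma(\Omega N,M)=t_\Gamma(N,M)-1<\infty.$$
Proposition \ref{Bounds} now yields
$$t_\Gamma(N,M)\le1+\min\big\{b(fM),\ b'\big((\Omega N)f\big)\big\}.$$
The first entry of the minimum depends only on $M$, and the second only on $N$. So $\Gamma$ and $\Gamma^{\rm op}$ satisfy (AC).

For each point $x$ of $\Spec C$, choose an $\cE(x)$-module $M_x$ of projective dimension $\phi(x)$, and regard it as a $\Gamma$-module. By Lemma \ref{Unbounded} and Lemma \ref{Node}(iii),
$$t_\Gamma(S_x\otimes_Af\Gamma,\ M_x)=t_A(S_x,M_x)=\phi(x)+1.$$
These numbers are finite and unbounded by Remark \ref{Fibers}. Therefore (UAC) fails for $\Gamma$ and for $\Gamma^{\rm op}$.
\end{proof}

\end{document}
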